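# The Margulis–Mochizuki theorem in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** In characteristic zero, an étale correspondence of hyperbolic curves without a core comes from Shimura curves. Krishnamoorthy asked for an analogue in characteristic $p$. We show that the answer depends on the field of definition. A correspondence of projective curves without a core that is not defined over $\overline{\mathbf F}_p$ comes from a modular curve of $\mathcal D$-elliptic sheaves, provided that $p$ is odd and either $p\ge 2g-2$ or there is no small finite orbit. Over $\overline{\mathbf F}_p$ the analogue fails. For every $p\ge5$ we construct an étale correspondence that has no finite orbit, does not lift, and preserves no non-constant isogeny class of abelian varieties or Drinfeld modules.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p$, and let $\mathbb F\subset k$ be the algebraic closure of $\mathbf F_p$. A *correspondence* is a diagram
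$$\mathcal X=(X\leftarrow Z\to Y)$$
of finite étale maps between smooth projective connected curves of genus at least $2$. It *has a core* if $k(X)\cap k(Y)\neq k$ inside $k(Z)$. A *clump* is a non-empty finite set $S\subset Z(k)$ that is a union of fibres of each of the two maps. We write $S_X$ for its image in $X$, and $g_X$ for the genus of $X$. A correspondence with a core has clumps.

### Known results

In characteristic zero, Mochizuki [Mo] deduced from Margulis's commensurator theorem [Ma] that the curves of a correspondence without a core are commensurable with Shimura curves.

Krishnamoorthy [K1] proved that a correspondence without a core has at most one clump, extending a theorem of Hallouin and Perret [HP]. He also proved that in characteristic zero it has none. Bellaïche [Be] bounded the number of finite orbits of self-correspondences. Two questions about a correspondence without a core in characteristic $p$ are posed in [K1].

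* **Question 3.16.** Is it related to a Hecke correspondence of Shimura varieties or Drinfeld modular varieties?
* **Question 9.7.** Does it have a clump, as the supersingular locus suggests?

The positive results on the first question that I know of, due to Xia [Xi] and Krishnamoorthy [K2], assume that the curve already carries a suitable $p$-divisible group or rank two local system.

### New results

Let $C_0$ be a smooth projective geometrically connected curve over $\mathbf F_q$, with a closed point $\infty$. Let $D$ be a quaternion division algebra over $\mathbf F_q(C_0)$, split at $\infty$, and let $\mathcal D$ be a maximal order. Laumon, Rapoport and Stuhler [LRS] constructed smooth projective curves over $\mathbf F_q(C_0)$ that classify $\mathcal D$-elliptic sheaves with level structure. These are the function field analogues of Shimura curves.

A *Drinfeld–Stuhler curve over $k$* is a connected component of the base change of such a curve along an embedding $\mathbf F_q(C_0)\hookrightarrow k$.

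**Theorem A.** *Let $p$ be odd. Let $\mathcal X$ be a correspondence over $k$ that has no core and is not defined over $\mathbb F$. Assume at least one of the following.*

1. *$p\ge 2g_X-2$.*
2. *$\mathcal X$ has no clump $S$ with $|S_X|<g_X-1$.*

*Then some connected finite étale cover $Z'\to Z$ has a finite étale map to a Drinfeld–Stuhler curve over $k$. The two pullbacks of the universal $\mathcal D$-elliptic sheaf to $Z'\times_XZ'$ are isogenous, and so are its two pullbacks to $Z'\times_YZ'$.*

Thus $X,Y,Z$ are commensurable with a Drinfeld–Stuhler curve, and $\mathcal X$ acts through Hecke correspondences. The global field and the quaternion algebra are constructed from the correspondence alone. Hypothesis (2) holds in particular when there is no clump, which is automatic in characteristic zero.

**Theorem B.** *Let $\mathcal X$ be a correspondence over $\mathbb F$ without a core. If $\mathcal X$ has a non-trivial first order deformation, or lifts to $W_2(\mathbb F)$, then it has a clump.*

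**Theorem C.** *For every $p\ge5$ there is a correspondence over $\mathbb F$ with no clump, and hence no core. Every correspondence over $\mathbb F$ with no clump has the following properties.*

1. *Its universal deformation ring over $W(\mathbb F)$ is $\mathbb F$. In particular, it does not lift to characteristic zero.*
2. *Let $A$ be an abelian variety or a Drinfeld module over a separable closure of $\mathbb F(Z)$. Suppose its isogeny class is stable under the absolute Galois groups of $\mathbb F(X)$ and $\mathbb F(Y)$. Then $A$ is geometrically isogenous to one defined over $\mathbb F$.*

Theorem C answers Question 9.7 negatively over $\mathbb F$. Its examples have no non-constant map to a Hecke correspondence of curves with a finite non-empty supersingular locus, because the preimage of that locus would be a clump. Part (2) excludes Siegel and Drinfeld modular varieties of any dimension, apart from maps into a single isogeny class. In this sense Question 3.16 also has a negative answer over $\mathbb F$.

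Theorem A leaves open the case $p=2$, and the case where $p<2g_X-2$ and a small clump exists. Theorem C leaves open $p=2,3$.

### Method

We spread $\mathcal X$ out in a family. On closed fibres, Frobenius destabilizes the Kodaira–Spencer extension and turns it into an oper. This produces infinitely many invariant rank two bundles on the generic fibre. Their Zariski closure in the moduli space of bundles is a curve, and Frobenius pullback gives that curve an $\mathbf F_q$-structure. This curve is $C_0$, and the universal bundle over it is a shtuka.

Several ideas are borrowed. Taking the closure of Frobenius-divided bundles in a moduli space is due to Esnault and Mehta [EM]. Our $m$-opers are a form of Hoshi's Frobenius-projective structures [Ho]; see also [Wa]. The link between liftings and supersingular divisors goes back to Ihara [Ih]. The tensor construction in §8 is similar to one of Spieß [Sp].

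## 2. Bundles on a correspondence

A *sheaf* $V$ on $\mathcal X$ is a pair of coherent sheaves $V_X,V_Y$ with an isomorphism between their pullbacks to $Z$. We call the common pullback $V_Z$. Morphisms, rational sections, divisors and connections on $\mathcal X$ are compatible pairs in the same way. The canonical bundle $\Omega$ and its dual $T$ are line bundles on $\mathcal X$.

Degree and stability always refer to $V_Z$. Put $\kappa=\deg\Omega>0$. Harder–Narasimhan filtrations commute with finite étale pullback, so they are defined on $\mathcal X$. A stable bundle on $\mathcal X$ is determined by $V_X$ and $V_Y$, since the gluing is unique up to a scalar.

Let $F$ denote absolute Frobenius. A bundle $V$ is *strongly semistable* if all $F^{n*}V$ are semistable. The bundle $F^*V$ has a canonical connection $\nabla$. By Cartier descent, $(F^*V,\nabla)$ determines $V$, and horizontal subbundles of $F^*V$ come from subbundles of $V$.

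An *oper* is a rank two bundle with connection $(W,\nabla)$ that has a line subbundle $L$ for which $\nabla$ induces an isomorphism $L\to (W/L)\otimes\Omega$. Then $L$ is the destabilizing subbundle of $W$. For $m\geq1$, an *$m$-oper* is a bundle $V$ such that $F^{m*}V$, with its canonical connection, is an oper. This property is unchanged by twisting with a line bundle.

We use the following facts about a correspondence without a core.

* **(K1)** Rational functions on $\mathcal X$ are constant. Hence the rational sections of a line bundle form a space of dimension at most one.
* **(K2)** There is at most one clump [K1, Theorem 9.6]. Hence every non-zero divisor on $\mathcal X$ is a multiple of it.
* **(K3)** Line bundles of degree zero on $\mathcal X$ are torsion [K1, Lemma 8.9].
* **(K4)** In a family of correspondences over an irreducible variety, if the generic fibre has no core, then no fibre has one [K1, Lemma 4.10].

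**Lemma 2.1.** *If $\mathcal X$ has a clump, then $\Omega^N$ has a non-zero rational section on $\mathcal X$ for some $N\ge1$ prime to $p$.*

*Proof.* Suppose there is a core, and take a non-constant $y\in k(X)\cap k(Y)$. If $dy=0$, then $y$ is a $p$-th power in both fields. After extracting roots we have $dy\ne0$, and $N=1$ works.

Suppose there is no core. By (K3), some $\Omega^N$ has a rational section $\omega\neq 0$. Take $N$ minimal. If $p\mid N$, then $\Omega^N=F^*\Omega^{N/p}$ has a canonical connection. Either $\nabla\omega/\omega$ is a non-zero rational section of $\Omega$, or $\omega$ is a $p$-th power. Both contradict minimality. ∎

## 3. Extensions and clumps

In this section $\mathcal X$ has no core. For $j\ge1$, let $H^1(\mathcal X,T^j)$ be the space of classes $\xi$ of extensions
$$0\to T^j\to E_\xi\to\mathcal O\to0$$
on $\mathcal X$. Since $T^j$ has no sections, this is the kernel of
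$$H^1(X,T^j)\oplus H^1(Y,T^j)\to H^1(Z,T^j).$$

It injects into $H^1(Z,T^j)$. Indeed, for the map $f:Z\to X$, the bundle $f_*\mathcal O/\mathcal O$ becomes trivial on a finite étale cover. So $T^j\otimes (f_*\mathcal O/\mathcal O)$ has no sections, and $f^*$ is injective on $H^1(T^j)$. The same holds for $Y$.

The *level* of $\xi\ne0$ is the least $n\ge0$ such that $F^{n*}E_\xi$ is unstable. It is $\infty$ if there is no such $n$.

**Proposition 3.1.** *Let $\xi\ne0$ have finite level $n$, and put $Q=p^n$. Then $\mathcal X$ has a clump $S$. The destabilizing subbundle $L\subset F^{n*}E_\xi$ has a rational section $s$ that lifts $1\in\mathcal O$. Its polar divisor is $aS$, where*
$$a\ge1,\qquad a|S|<jQ\kappa/2 .$$
*If $n\geq1$, then $\nabla s\ne0$. If $j=1$ and $Q\ge4$, then $a=1$, $|S|=(Q-1)\kappa/2$, and $E_\xi$ is an $n$-oper.*

*Proof.* We have $\deg L>-jQ\kappa/2$, so $L\to\mathcal O$ is non-zero. This gives $s$, and its polar divisor has degree less than $jQ\kappa/2$.

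If $n=0$, then $s$ has a pole because $\xi\ne0$. If $n\geq1$, then $L$ is not horizontal, by minimality of $n$. So $\nabla s$ is a non-zero rational section of $T^{jQ}\otimes\Omega$. This bundle has negative degree, so again $s$ has a pole. By (K2), the polar divisor is $aS$ for a clump $S$.

Now let $j=1$ and $Q\ge4$. The divisor of $\nabla s$ is $-bS$, with $b|S|=(Q-1)\kappa$ and $1\le b\le a+1$. Hence
$$Q-1<\frac{b}{2a}\,Q .$$
If $a\ge2$ or $b=1$, then $b/2a\le3/4$, which contradicts $Q\ge4$. So $a=1$ and $b=2$. The map $L\to (F^{n*}E_\xi/L)\otimes\Omega$ vanishes on the divisor $(2a-b)S=0$. It is therefore an isomorphism. ∎

**Proposition 3.2.** *If $k=\mathbb F$, every non-zero $\xi$ has finite level.*

*Proof.* Suppose $E=E_\xi$ is strongly semistable. Twist $E_Z$ to have degree zero. Its Frobenius pullbacks are semistable and defined over one finite field, so two of them are isomorphic. By [LS], a Frobenius-periodic bundle is trivial on a finite étale cover. So for some $n$, the bundle $\mathbf P(F^{n*}E)$ becomes trivial on a finite étale cover of $Z$.

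In such a trivialization, the subbundle $F^{n*}T^j$ is given by a rational function $u$. This function is non-constant, because the subbundle has smaller slope than $F^{n*}E$. Two trivializations on a connected projective curve differ by an element of $\mathrm{PGL}_2(\mathbb F)$.

The curves $X,Y,Z$ have the same universal pro-étale cover. The pair $T^j\subset E$ is defined on both $X$ and $Y$. Hence $\pi_1(X)$ and $\pi_1(Y)$ both preserve the field $\mathbb F(u)$, and each acts on it through a finite subgroup of $\mathrm{PGL}_2(\mathbb F)$.

These two subgroups generate a finite group $G$, because they lie in $\mathrm{PGL}_2$ of a finite field. Then $\mathbb F(u)^G\subset\mathbb F(X)\cap\mathbb F(Y)$, so there is a core. This is a contradiction. ∎

**Corollary 3.3.** *Let $k=\mathbb F$. If some non-zero class in $H^1(\mathcal X,T)$ has level $n$ with $Q=p^n\ge4$, then $\dim H^1(\mathcal X,T)=1$.*

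*Proof.* We have $|S|=(Q-1)\kappa/2$. Let another non-zero class have level $n'$, and put $Q'=p^{n'}$. From $|S|<Q'\kappa/2$ we get $Q'\ge Q$. Then $|S|=(Q'-1)\kappa/2$, so $n'=n$.

Thus for every $\xi$ there is a section $s_\xi$ of $(F^{n*}E_\xi)(S)$ lifting $1$. It is unique because $\deg T^Q(S)<0$. The map $\xi\mapsto\nabla s_\xi$ is additive, $Q$-semilinear and injective. Its target has dimension at most one by (K1). ∎

**Proof of Theorem B.** Étale covers deform uniquely, so first order deformations of $\mathcal X$ are classified by $H^1(\mathcal X,T)$.

Given a lift to $W_2(\mathbb F)$, the local lifts of Frobenius form a torsor under $T^p$, compatibly with étale maps [DI]. Its class in $H^1(\mathcal X,T^p)$ is non-zero. Otherwise a global lift $\tilde F$ on $Z$ would give a non-zero map $d\tilde F/p:\Omega^p\to\Omega$.

In both cases, Propositions 3.2 and 3.1 give a clump. ∎

## 4. The Kodaira–Spencer class

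In §§4–8, $\mathcal X$ is as in Theorem A. Replacing $Z$ by a connected finite étale cover preserves the hypotheses. Since $p$ is odd, we may therefore assume:

**(∗)** Every $2$-torsion line bundle on $X$ is trivial on $Z$, and there is a line bundle $\theta$ on $\mathcal X$ with $\theta^2\cong\Omega$.

For the second condition, choose theta characteristics on $X$ and $Y$, and trivialize their difference on a cover of $Z$.

**Proposition 4.1.** *The correspondence $\mathcal X$ has no clump, and $\dim H^1(\mathcal X,T)\le1$. For every $m\ge1$ it carries an $m$-oper with trivial determinant.*

*Proof.* Correspondences form a Deligne–Mumford stack, locally of finite type over $\mathbb F$, with tangent spaces $H^1(\mathcal X,T)$. Lift $\mathcal X$ to a $k$-point of an étale chart. Let $B$ be a smooth dense open subset of the closure of its image, and put $K=\mathbb F(B)\subset k$.

Since $\mathcal X$ is not defined over $\mathbb F$, we have $\dim B\ge1$. Shrink $B$ so that it has a nowhere vanishing vector field $\delta$. On the family over $B$, the vector fields that project to a multiple of $\delta$ form an extension
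$$0\to T\to E\to\mathcal O\to0 .$$
It is non-split on every fibre, because $B$ is unramified over the moduli stack.

Let $n$ be its level on $\mathcal X$. If $n$ is finite, the section $s$ of Proposition 3.1 is defined over $K$, because Harder–Narasimhan filtrations commute with field extension. We show that $n=\infty$.

*Step 1: $1\le n<\infty$ is impossible.* The canonical connection on $F^{n*}E$ allows differentiation along all derivations, including those that are non-zero on $K$. So $\partial\mapsto\nabla_\partial s$ is a rational linear map $E\to T^Q$ on $\mathcal X$.

This map is non-zero on $T$. Its kernel therefore contains a unique rational section $s_0$ of $E$ lifting $1$. Then $y=s-F^{n*}s_0$ is a rational section of $T^Q$, and for the relative connection we have $\nabla y=\nabla s\ne0$.

Put $\eta=\nabla y/y$, a non-zero rational section of $\Omega$ on $\mathcal X$. By (K1), $y$ is a constant multiple of $\eta^{-Q}$. But $\eta^{-Q}$ is horizontal, a contradiction.

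*Step 2: $n=0$ is impossible.* In this case there is a clump with
$$0<a|S_X|<g_X-1,$$
so hypothesis (2) fails. We show that hypothesis (1) fails as well.

The section $s$ is a derivation $\partial$ of $K(Z)$ that extends $\delta$ and preserves $K(X)$ and $K(Y)$. Let $\omega$ be a section of $\Omega^N$ as in Lemma 2.1. Its divisor is $\beta S$, where $\beta|S_X|=N(2g_X-2)$. In particular $\omega$ is regular, so we may take it to be defined over $K$. By (K1), $\mathrm{Lie}_\partial\,\omega/\omega$ is constant.

We claim that $\beta\equiv Na\pmod p$. Let $x$ be a closed point of $X_K$ below $S_X$. If its residue field is inseparable over $K$, then $p$ divides both $a$ and $\beta$, and the claim holds.

Otherwise a uniformizer $z$ at $x$ is an étale coordinate. Write
$$\omega=h\,dz^N,\qquad\partial=\partial_0+v\,\frac{d}{dz},\qquad \partial_0z=0.$$
Here $\partial_0$ preserves the local ring, $h$ has order $\beta$, and $v$ has order $-a$. We have
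$$\mathrm{Lie}_\partial\,\omega/\omega=\partial_0h/h+vh'/h+Nv' .$$
The first term is regular. The coefficient of $z^{-a-1}$ is $\beta-Na$ times the leading coefficient of $v$. This proves the claim.

Since $p\nmid N$, it follows that $p$ divides $2g_X-2-a|S_X|$. This number lies strictly between $0$ and $2g_X-2$, so hypothesis (1) fails.

*Step 3: conclusion.* We now know that $n=\infty$. Fix $m\ge1$. By openness of semistability, $F^{m*}E$ is semistable on the fibres over a dense open set $B_m\subset B$.

Let $b\in B_m(\mathbb F)$. By (K4) and Proposition 3.2, $E_b$ has finite level $n_b>m$. By Proposition 3.1, $E_b$ is an $n_b$-oper, and the clump of $\mathcal X_b$ has $(p^{n_b}-1)\kappa/2$ points.

Corollary 3.3 and semicontinuity give $\dim H^1(\mathcal X,T)\le1$.

Carrying an effective divisor of given degree is a closed condition on $B$. So a clump on $\mathcal X$ would bound the sizes of the clumps of all the $\mathcal X_b$. These sizes are unbounded, so $\mathcal X$ has no clump.

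Finally, $F^{(n_b-m)*}E_b$ is a semistable $m$-oper. Its determinant is an odd power of $\Omega$, so a twist of it has determinant $\Omega$. Semistable bundles of fixed rank and degree are bounded. Hence the semistable $m$-opers with determinant $\Omega$ are parametrized by a $B$-scheme of finite type. Its image contains $B_m(\mathbb F)$, so it contains the generic point. Thus $\mathcal X$ carries such an $m$-oper. Twist it by $\theta^{-1}$. ∎

## 5. Rigidity of opers

The support of a non-zero torsion sheaf on $\mathcal X$ would be a clump. So every sheaf on $\mathcal X$ is locally free. In particular, a non-zero map of line bundles is an isomorphism, and every bundle has Jordan–Hölder factors in the abelian category of sheaves on $\mathcal X$. We call these simply its *factors*.

For an $m$-oper $V$, write $W=F^{m*}V$ and $R=W/L$.

**Lemma 5.1.**

1. *An $m$-oper is stable on every connected finite étale cover of $Z$.*
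2. *An $m$-oper $V$ is either simple, or has two factors whose degrees differ by $\kappa/p^m$. In both cases $\mathrm{Hom}_{\mathcal X}(V,V\otimes\Omega)=0$.*
3. *A semistable rank two bundle on $\mathcal X$ is either strongly semistable, or an $m$-oper for a unique $m$.*

*Proof.* Let $N\subset V$ be a line subbundle on a cover of $Z$. Then $F^{m*}N$ is horizontal, so it differs from $L$ and maps non-trivially to $R$. Since $R$ has smaller slope than $W$, this proves (1).

If $N$ is defined on $\mathcal X$, then $F^{m*}N\cong R$. This gives the degree difference in (2). In either case $V$ and $V\otimes\Omega$ have no factors of the same slope, so there is no non-zero map between them.

For (3), let $m$ be least such that $F^{m*}V$ is unstable. The destabilizing subbundle $L$ is not horizontal. So $L\to R\otimes\Omega$ is non-zero, and hence an isomorphism. By (1), no other $m$ is possible. ∎

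Let $\Sigma_m$ be the set of isomorphism classes of $m$-opers on $\mathcal X$ with trivial determinant. These sets are non-empty and disjoint, and $F^*\Sigma_{m+1}\subset\Sigma_m$.

On $\mathcal X[\epsilon]=\mathcal X\times_{\mathbf F_p}\mathrm{Spec}\,\mathbf F_p[\epsilon]/(\epsilon^2)$, let $F$ act on the first factor only. Let $V_\epsilon$ be a first order deformation of $V\in\Sigma_m$ with trivial determinant. The obstruction to extending $L$ to a line subbundle of $F^{m*}V_\epsilon$ is a class
$$o(V_\epsilon)\in H^1(\mathcal X,L^{-1}\otimes R)=H^1(\mathcal X,T).$$
The map $o$ is $p^m$-semilinear.

**Lemma 5.2.** *The set $\Sigma_m$ is finite, and all its members give the same bundle $P_m$ on $Z$. For each $V\in\Sigma_m$, the map $o$ is injective.*

*Proof.* We first show that $R$ determines $V$. Let $\mathrm{pr}:W\to R$ be the projection. The formula
$$w\mapsto j^1(\mathrm{pr}\,w)-(\mathrm{pr}\otimes1)\nabla w$$
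defines a linear isomorphism from $W$ to the jet bundle $J^1R$. Under this isomorphism, the operator $(\mathrm{pr}\otimes1)\nabla$ depends only on $R$.

So two opers with quotient $R$ differ by a map $J^1R\to R\otimes\Omega^2$. Such a map is zero, because the factors of $J^1R$ are $R$ and $R\otimes\Omega$. Thus $R$ determines $(W,\nabla)$, and hence $F^{(m-1)*}V$.

For $1\le i<m$, the bundle $F^{i*}V$ has at most one connection, by Lemma 5.1(2). So it determines $F^{(i-1)*}V$. By descending induction, $R$ determines $V$.

Triviality of the determinant gives $R^2\cong T$. So $R$ is unique up to a $2$-torsion line bundle on $\mathcal X$. Since $p$ is odd, twisting $V$ by such a bundle twists $R$ by the same bundle. Hence $\Sigma_m$ is a single orbit under these twists. The first assertion now follows from (∗).

The proof that $R$ determines $V$ also works over $k[\epsilon]$. Each Hom group used there is filtered by subspaces of the corresponding group over $k$, so it still vanishes. If $o(V_\epsilon)=0$, then $F^{m*}V_\epsilon$ is an oper whose quotient satisfies $R_\epsilon^2\cong T[\epsilon]$. Since $p$ is odd, $R_\epsilon$ is the trivial deformation. Hence so is $V_\epsilon$. ∎

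## 6. Construction of the global field

Let $\overline M_X,\overline M_Y,\overline M_Z$ be the projective moduli spaces of semistable rank two bundles with trivial determinant. Put
$$\overline M=\overline M_X\times_{\overline M_Z}\overline M_Y,$$
and let $M\subset\overline M$ be the preimage of the stable locus of $\overline M_Z$.

The points of $M$ over $k$ or $k[\epsilon]$ are the isomorphism classes of stable rank two bundles with trivial determinant on $\mathcal X$ or $\mathcal X[\epsilon]$. By Tsen's theorem, the same description holds over the function field of a curve over $k$.

Pulling back families by absolute Frobenius defines a $k$-morphism $\Phi:V\mapsto F^*V$ on the open subsets of $M$ and $\overline M_Z$ where $F^*V$ is stable. It is the composite of the relative Frobenius of the moduli space and the *Verschiebung*, which is pullback by the relative Frobenius of the curves.

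Let $\Gamma\subset M$ be the closure of $\bigcup_m\Sigma_m$.

**Lemma 6.1.** *We have $\dim\Gamma=1$. The scheme $M$ is a smooth curve at every point of $\Sigma_m$ that lies on a one-dimensional component of $\Gamma$. The map $\Phi$ sends each one-dimensional component dominantly to such a component, and is purely inseparable of degree $p$ on it.*

*Proof.* By Lemma 5.2 and Proposition 4.1, the tangent space of $M$ at a point of $\Sigma_m$ has dimension at most one. The union of the $\Sigma_m$ is infinite. This gives the first two assertions.

The $\Sigma_m$ are finite and $\Phi(\Sigma_{m+1})\subset\Sigma_m$. So $\Phi$ sends one-dimensional components dominantly to one-dimensional components.

The condition $\mathrm{Hom}_{\mathcal X}(F^*V,F^*V\otimes\Omega)=0$ is open, and it holds on $\Sigma_m$ for $m\geq2$. Where it holds, $F^*V$ has only one connection and so determines $V$. Thus $\Phi$ is generically injective on each component.

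Finally, the Verschiebung is unramified at the points corresponding to $\Sigma_m$ for $m\ge2$, because the injective map $o$ factors through its tangent map. So the degree of $\Phi$ is exactly $p$. ∎

The closure of $\{P_m\}$ in $\overline M_Z$ is therefore one-dimensional, and $\Phi$ acts on its finite set of one-dimensional components. Choose a periodic component, of exact period $\nu$, and put $q=p^\nu$.

After applying a power of $\Phi$, we may assume that this component contains infinitely many $P_{j\nu}$. It then contains all of them. Let $C$ be its normalization, and let $e:C\to\overline M_Z$ be the natural map. Then
$$e(C)\text{ contains only finitely many }P_m\text{ with }\nu\nmid m. \tag{6.1}$$
Otherwise $\Phi^i(e(C))$ would meet $e(C)$ in infinitely many points for some $0<i<\nu$, contradicting the exact period.

Among the components of $\Gamma$ that dominate $e(C)$, choose one that is periodic under $\Phi^\nu$. Let $\widetilde C$ be its smooth projective model. We get maps $\widetilde C\to\overline M$ and $\rho:\widetilde C\to C$.

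Let $\varphi:C\to C$ be induced by $\Phi^\nu$. Some power $\varphi^j$ lifts to $\widetilde C$, where it is purely inseparable of degree $q^j$ by Lemma 6.1. So $\varphi$ is purely inseparable of degree $q$. It therefore gives an isomorphism $C^{(q)}\cong C$.

It follows that
$$C=C_0\otimes_{\mathbf F_q}k,$$
where $C_0$ is a curve over $\mathbf F_q$ and $\varphi$ is its Frobenius. To see this, apply Lang's theorem to the section ring of an invariant ample line bundle. One may take $\Omega_C^{\pm1}$ or, in genus one, the bundle of a fixed point of $\varphi$.

On $Z\times_kC=Z\times_{\mathbf F_q}C_0$, put $\tau=(F_Z^\nu\times\mathrm{id}_{C_0})^*$. Let $\mathcal E$ be the geometrically stable bundle on $Z_{k(C)}$ given by the generic point of $e$.

Pullback by the absolute $q$-Frobenius is $(\mathrm{id}\times\varphi)^*\tau$. So the relation $\Phi^\nu e=e\varphi$ says that $\tau\mathcal E$ and $\mathcal E$ become isomorphic after a field extension. Since Hom commutes with field extension, there is an isomorphism
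$$\psi:\tau\mathcal E\xrightarrow{\ \sim\ }\mathcal E .$$

## 7. The local structure of $(\mathcal E,\psi)$

A *lattice* at $c\in C(k)$ is an extension $\Lambda$ of $\mathcal E$ to a vector bundle on $Z\times\mathrm{Spec}\,\mathcal O_{C,c}$. We write $\pi$ for a uniformizer, and $\bar\Lambda=\Lambda/\pi\Lambda$ for the reduction. We call $\Lambda$ semistable if $\bar\Lambda$ is.

By Langton [La], repeated elementary modification along the destabilizing quotient turns any lattice into a semistable one. The reduction of a semistable lattice has class $e(c)$. If $e(c)$ is stable, the semistable lattice is unique up to powers of $\pi$.

For a lattice $\Lambda$ at $c$, put $\Psi\Lambda=\psi(\tau\Lambda)$. This is a lattice at $\varphi(c)$, and its reduction is $F^{\nu*}\bar\Lambda$.

Call $c$ *good* if $e(c)$ is strongly semistable, and *bad* otherwise. If $c$ is good, then so is $\varphi(c)$.

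**Lemma 7.1.** *There is a point $\lambda\in C(k)$, not periodic under $\varphi$, such that the bad points are exactly the points $\varphi^{-j}(\lambda)$ for $j\ge1$. Moreover $e(\varphi^{-j}\lambda)=P_{j\nu}$.*

*Proof.* Let $c$ be bad. Strictly semistable rank two bundles are strongly semistable, so $e(c)$ is stable. A point $\tilde c\in\widetilde C$ above $c$ therefore gives a bundle $V$ on $\mathcal X$. By Lemma 5.1(3), $V\in\Sigma_m$ for some $m$, and $e(c)=P_m$. If $m>\nu$, then $e(\varphi c)=P_{m-\nu}$.

Suppose $m\le\nu$. We claim that $\varphi(c)$ is good. The generic bundle over $\widetilde C$ extends to a bundle on $\mathcal X\times\mathrm{Spec}\,\mathcal O_{\widetilde C,\tilde c}$ with reduction $V$. Indeed, semistable lattices on $X$ and on $Y$ agree on $Z$ after scaling.

Pull this bundle back by the absolute $q$-Frobenius. The new reduction $F^{\nu*}V$ has two factors whose degrees differ by $p^{\nu-m}\kappa\ge\kappa$. Langton's modifications take place on $\mathcal X$ and preserve the factors of the reduction. They end with a semistable bundle $V'$ on $\mathcal X$ whose class on $Z$ is $e(\varphi c)$. By Lemma 5.1(2), $V'$ is not an $m'$-oper for any $m'$. By Lemma 5.1(3), it is strongly semistable. This proves the claim.

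So an orbit that contains a bad point is infinite and has a last bad point $c$. For some $m\le\nu$ we have $e(\varphi^{-j}c)=P_{m+j\nu}$ for all $j\ge0$. By (6.1), $m=\nu$.

Such an orbit exists because $P_\nu\in e(C)$. It is unique because $e$ is injective outside a finite set. ∎

**Lemma 7.2.** *Let $\Lambda$ be a semistable lattice at $\varphi^{-1}(\lambda)$, so that $\Psi\Lambda$ reduces to the oper $W=F^{\nu*}P_\nu$. Put*
$$\Lambda'=\pi^{-1}\ker(\Psi\Lambda\to W/L)\ \supset\ \Psi\Lambda .$$
*Then $\Lambda'$ is semistable, $\Lambda'/\Psi\Lambda$ is a line bundle on $Z$, and the kernel of $W\to\bar\Lambda'$ is $L$.*

*Proof.* The last two assertions follow from the definition. The bundle $\bar\Lambda'$ is an extension of $L$ by $W/L$. Its class $\xi\in H^1(Z,T)$ is the obstruction to extending $L$ to $\Psi\Lambda/\pi^2\Psi\Lambda$.

Take $\tilde c\in\widetilde C$ above $\varphi^{-1}(\lambda)$. By Lemma 6.1, $\widetilde C\to M$ is an open immersion near $\tilde c$. A non-zero tangent vector at $\tilde c$ therefore gives a non-trivial deformation $V_\epsilon$. By Lemma 5.2,
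$$0\ne o(V_\epsilon)\in H^1(\mathcal X,T)\subset H^1(Z,T).$$

On $Z$, the deformation $V_\epsilon$ is the pullback of $\Lambda/\pi^2\Lambda$ under $\rho$. So $o(V_\epsilon)$ is a scalar multiple of $\xi$. Hence $\xi$ is a non-zero element of $H^1(\mathcal X,T)$. Since $\mathcal X$ has no clump, $\xi$ has infinite level by Proposition 3.1. Thus $\bar\Lambda'\cong L\otimes E_\xi$ is semistable. ∎

The finite orbits of $\varphi$ are the closed points of $C_0$. At these points we take $\pi\in\mathbf F_q(C_0)$.

**Lemma 7.3.** *Let $c$ have period $d$. Then one of the following holds.*

* *Even case. There is a lattice $\Lambda$ at $c$ with $\Psi^d\Lambda=\pi^a\Lambda$ for some integer $a$.*
* *Odd case. There is a decreasing chain of lattices $(\Lambda_i)_{i\in\mathbf Z}$ at $c$, with $\Lambda_{i+2}=\pi\Lambda_i$ and with line bundle quotients, such that $\Psi^d\Lambda_i=\Lambda_{i+j}$ for a fixed odd $j$.*

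*Proof.* The point $c$ is good by Lemma 7.1. So if $\Lambda$ is semistable, then so is $\tau^d\Lambda$.

Scale the $d$-th iterate of $\psi$ by a power of $\pi$ to get a map $\phi:\tau^d\Lambda\to\Lambda$ with non-zero reduction $\bar\phi$. Its determinant is $\pi^h$ times a unit. Choose a semistable $\Lambda$ with $h$ minimal. If $h=0$, we are in the even case.

Suppose $h>0$. Then $\bar\phi$ is a rank one map between semistable bundles of degree zero. So its image $I$ and its kernel $J$ are line subbundles of degree zero.

Suppose first that $\tau^dI\ne J$. Then $\bar\phi$ maps $\tau^dI$ isomorphically onto $I$. So in suitable local bases the $n$-th iterate of $\phi$ is $\mathrm{diag}(1,\pi^{nh})$. Its images in $\Lambda/\pi^n\Lambda$ form a compatible system of line subbundles lifting $I$. By Grothendieck's existence theorem, $\mathcal E$ has a line subbundle of degree zero over $k((\pi))$. This contradicts geometric stability.

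Hence $\tau^dI=J$. Let $\Lambda_1\subset\Lambda$ be the preimage of $I$. It is semistable, since its reduction is an extension of line bundles of degree zero.

Choose local bases $e_1,e_2$ of $\tau^d\Lambda$ and $v_1,v_2$ of $\Lambda$ with $\phi e_1=v_1$ and $\phi e_2=\pi^hv_2$. Then
$$\Lambda_1=\langle v_1,\pi v_2\rangle,\qquad \tau^d\Lambda_1=\langle\pi e_1,e_2\rangle,\qquad \phi(\tau^d\Lambda_1)=\langle\pi v_1,\pi^hv_2\rangle .$$
If $h\ge2$, then $\pi^{-1}\phi:\tau^d\Lambda_1\to\Lambda_1$ has determinant of order $h-2$, contradicting minimality. So $h=1$. Then $\phi(\tau^d\Lambda)=\Lambda_1$ and $\phi(\tau^d\Lambda_1)=\pi\Lambda$, which is the odd case. ∎

## 8. Proof of Theorem A

Since $\lambda$ is not periodic, it defines an embedding $\mathbf F_q(C_0)\hookrightarrow k$.

We recall the definition from [LRS, §2]. A *$\mathcal D$-elliptic sheaf* over $Z$ with zero $\lambda$ is an increasing chain $(\mathcal F_i)$ of rank four bundles on $Z\times C$ with right $\mathcal D$-action, together with compatible $\mathcal D$-linear injections $t:\tau\mathcal F_i\to\mathcal F_{i+1}$. These must satisfy:

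* $\mathcal F_{i+2\deg\infty}=\mathcal F_i(\infty)$;
* $\mathcal F_{i+1}/\mathcal F_i$ is a rank two bundle on $Z\times\{c\}$ for some $c$ above $\infty$;
* the cokernel of $t$ is a rank two bundle on $Z\times\{\lambda\}$.

Two such sheaves are *isogenous* if they are isomorphic over $k(C)$, compatibly with $D$ and $t$.

Level structures exist on a finite étale cover of the base. With a non-trivial level structure, and up to shifting the index, these objects are classified by a smooth curve over $k$. That curve is projective if $D$ is a division algebra [LRS, §§4–6]. If $D$ is split, it is Drinfeld's affine modular curve [BS].

### Step 1: slopes

After trivializing $\det\mathcal E$, we may regard $\det\psi$ as an element of $k(C)^\times$. For an orbit $O\subset C(k)$ of $\varphi$, put
$$s_O(\mathcal E)=\tfrac12\sum_{c\in O}\mathrm{ord}_c\det\psi .$$
These numbers do not depend on the trivialization, and their sum is zero. For a finite orbit, $s_O=a$ in the even case of Lemma 7.3, and $s_O=j/2$ in the odd case.

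Fix an extension of $\mathcal E$ to $Z\times C$, with lattices $\Lambda^0_c$. For almost all $c$, the reduction of $\Lambda_c^0$ is stable and $\Psi\Lambda^0_c=\Lambda^0_{\varphi c}$.

On an infinite orbit $O$, put $\Lambda_c=\Lambda_c^0$ far in the past. Continue by $\Lambda_{\varphi c}=\Psi\Lambda_c$, except that at $\lambda$ we take the lattice $\Lambda'$ of Lemma 7.2. By Lemmas 7.1 and 7.2, all these lattices are semistable. So far in the future $\Lambda_c=\pi^a\Lambda^0_c$ for an integer $a$. Comparing determinants gives
$$a=s_O\ \text{ if }\lambda\notin O,\qquad a=s_O-\tfrac12\ \text{ if }\lambda\in O. \tag{8.1}$$

Thus $s_O\notin\mathbf Z$ exactly for the orbit of $\lambda$ and for the odd places. Since the slopes sum to zero, the number of odd places is odd.

Call one of them $\infty$. Let $D$ be the quaternion algebra over $\mathbf F_q(C_0)$ ramified exactly at the others, and let $\mathcal D$ be a maximal order.

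### Step 2: normalization

We need the following fact.

**(8.2)** The map $h\mapsto(\sum_{c\in O}\mathrm{ord}_ch)_O$ identifies $k(C)^\times/\{\tau(h)/h\}$ with the group of finitely supported integer families of sum zero.

Indeed, a divisor has all orbit sums zero exactly when it has the form $(\tau-1)A$. Surjectivity follows because $\tau-1$ is surjective on $\mathrm{Pic}^0(C)$, by Lang's theorem. For injectivity, suppose $\mathrm{div}\,h=(\tau-1)A$. The class of $A$ is invariant, so $A$ is equivalent to a divisor defined over $\mathbf F_q$. It remains to note that $\tau-1$ is surjective on $k^\times$.

By Tsen's theorem, $D$ splits over $\mathbb F(C_0)$. Let $H$ be its simple right module over that field. It has dimension two, and there is a $D$-linear isomorphism $\psi_H:\tau H\to H$.

Extend $H$ to a $\mathcal D$-stable bundle on $C_0\otimes\mathbb F$, and then extend scalars to $k$. Define $\Psi$ and $s_O(H)$ as before. On infinite orbits, $\psi_H$ is an isomorphism of these bundles, so $s_O(H)=0$.

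At a point over a place where $D$ splits, the $\mathcal D$-stable lattice $H_0$ is unique up to scaling. So $s_O(H)\in\mathbf Z$.

At a point over a ramified place of degree $d$, the order $\mathcal D$ becomes an Iwahori order. Its stable lattices form one chain $(H_i)$ with $H_{i+2}=\pi H_i$. The residue field $\mathbf F_{q^{2d}}$ of $\mathcal D$ acts on the successive quotients through two conjugate embeddings, alternately. The operator $\Psi^d$ exchanges these embeddings, so it shifts the chain by an odd amount. Thus $s_O(H)\in\frac12+\mathbf Z$.

By (8.2), we may multiply $\psi$ by a rational function so that
$$s_O(\mathcal E)+s_O(H)=\begin{cases}\ \ \tfrac12&\text{if }\lambda\in O,\\ -\tfrac12&\text{if }O=\infty,\\ \ \ 0&\text{otherwise.}\end{cases}$$

### Step 3: the $\mathcal D$-elliptic sheaf

Put $\mathcal F=\mathcal E\otimes H$ and $t=\psi\otimes\psi_H$. We choose $\mathcal D$-stable lattices in $\mathcal F$, orbit by orbit. On all but finitely many orbits, $t$ is an isomorphism for the fixed extensions, and we keep those. The remaining orbits are of four types.

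*An infinite orbit.* Tensor the lattices $\Lambda_c$ of Step 1, formed with the normalized $\psi$, with the fixed extension of $H$. By (8.1), they agree with the fixed lattices at almost all points. The map $t$ is an isomorphism except at $\lambda$, where its cokernel is a rank two bundle on $Z$.

*An even place.* At one point of the orbit take $\Lambda\otimes H_0$. It is fixed by $\Psi^d$. Transport it around the orbit by $\Psi$.

*An odd place other than $\infty$.* At one point of the orbit take
$$\sum_i\Lambda_i\otimes H_{-i}=\Lambda_0\otimes H_0+\Lambda_1\otimes H_{-1}.$$
In a basis adapted to $H_0\subset H_{-1}$, this is $\Lambda_0\oplus\Lambda_1$, so it is a vector bundle. It is fixed by $\Psi^d$, which shifts the two chains by opposite amounts. Transport it around the orbit.

*The place $\infty$, of degree $d$.* Put $G=\Lambda_0\otimes H_0$ at one point. Then $\Psi^dG=\Lambda_{-1}\otimes H_0\supset G$ and $\Psi^{2d}G=\pi^{-1}G$. The last relation defines $\Psi^iG$ for all $i\in\mathbf Z$. For $\mathcal F_i$, use the lattices $\Psi^iG,\dots,\Psi^{i+d-1}G$ at the $d$ points above $\infty$.

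These lattices glue to bundles $\mathcal F_i$ on $Z\times C$, and the three axioms hold by construction. On a connected finite étale cover $Z'\to Z$ carrying a level structure, we obtain a map from $Z'$ to the modular curve.

### Step 4: the map is étale

Suppose the map kills a non-zero tangent vector. Along that vector, $(\mathcal F_i,t)$ is a trivial first order deformation.

Frobenius kills the square-zero ideal, so $\tau\mathcal F_i$ is canonically constant along the vector. On $Z\times\{\lambda\}$, this trivialization is the canonical connection. Hence the kernel of $t$ on $Z\times\{\lambda\}$ is horizontal in the given direction.

By Lemma 7.2, this kernel is $L^{\oplus2}\subset W^{\oplus2}$. Since $W$ is an oper, $L$ is not horizontal at any point. This is a contradiction.

So the map is unramified, and hence finite étale onto a component of the modular curve. That component is projective, so $D$ is a division algebra.

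### Step 5: the isogenies

Let $Z_2$ be a component of $Z'\times_XZ'$, and let $\mathcal E_1,\mathcal E_2$ be the two pullbacks of $\mathcal E$. They are stable, by Lemma 5.1(1) and openness of stability. Over $k(\widetilde C)$ they are isomorphic, because there $\mathcal E$ comes from $X$.

So there is an isomorphism $u:\mathcal E_1\to\mathcal E_2$ over $k(C)$, and
$$\psi\circ\tau u=h\,u\circ\psi$$
for some $h\in k(C)^\times$. Taking determinants gives $h^2=\tau(\det u)/\det u$. The group in (8.2) is torsion-free, so we may rescale $u$ to make $h=1$.

Then $u\otimes\mathrm{id}_H$ is the required isogeny. The same argument applies to $Y$. This proves Theorem A. ∎

## 9. Proof of Theorem C

Let $k=\mathbb F$ and $p\ge5$. An automorphism fixing a smooth point has *depth* $m\geq1$ there if it acts on a uniformizer by $z\mapsto z+cz^{m+1}+\cdots$ with $c\ne0$.

Such an automorphism multiplies a rational section $\omega\ne0$ of $\Omega^N$ by
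$$1+c\,\bigl(\mathrm{ord}\,\omega+N(m+1)\bigr)z^m+\cdots .$$
So if it preserves $\omega$, then
$$\mathrm{ord}\,\omega+N(m+1)\equiv0\pmod p. \tag{9.1}$$
We will produce two automorphisms with a common fixed point whose depths are different modulo $p$.

### Step 1: two curves with a common cover

Put $n=(p+1)/2$. For $m\in\{2,n\}$, let $A_m$ be the smooth projective curve
$$y^m=x^{p+1}-1 .$$
Its genus is $(m-1)(p-1)/2\ge2$. Put $w=x^{p+1}$. The map $w:A_m\to\mathbf P^1$ is Galois.

In the coordinates $u=1/(x-1)$ and $v=yu^{(p+1)/m}$, the curve is $v^m=u^p+u+1$. Choose $c\ne0$ with $c^p+c=0$. Then $u\mapsto u+c$ defines an automorphism $\sigma_m$ of order $p$, with rational quotient. Its only fixed point lies over $x=1$. In the local parameter $u^{-1/m}$, one sees that it has depth $m$.

Call two pointed curves *equivalent* if they have a common pointed connected finite étale cover. This is an equivalence relation.

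Map $A_2$ to $\mathbf P^1$ by $s=w$, and map $A_n$ to $\mathbf P^1$ by
$$s=-\frac{(w-1)^2}{4w},\qquad\text{so that}\qquad 1-s=\frac{(w+1)^2}{4w}.$$
Both maps are unramified outside $s=0,1,\infty$. For both, the ramification indices over these three points are uniformly $p+1$, $2$ and $p+1$. By Abhyankar's lemma, the normalized fibre product is étale over both curves. So points with the same value of $s$ are equivalent.

The map $x\mapsto1/x$ lifts to an automorphism of $A_2$. If $a^{p+1}=-1$, then
$$(x-a)^{p+1}-(1-a^px)^{p+1}=2(x^{p+1}-1).$$
So $x\mapsto(x-a)/(1-a^px)$ lifts to an automorphism of $A_n$, which sends $x=a$ to $x=0$.

Labelling points by their value of $w$, we obtain
$$(A_2,1)\sim(A_n,-1)\sim(A_n,0)\sim(A_2,\infty)\sim(A_2,0)\sim(A_n,1).$$

Hence $A_2$ and $A_n$ have a common universal pro-étale cover $\widetilde Z$, with a point $\tilde z$ above both fixed points. The automorphisms $\sigma_2$ and $\sigma_n$ lift to automorphisms $\sigma,\sigma'$ of $\widetilde Z$ that fix $\tilde z$. They have order $p$, and their depths at $\tilde z$ are $2$ and $n$.

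### Step 2: the correspondence

We construct curves $X$ and $Y$, covered by $\widetilde Z$, whose fundamental groups together generate a group containing $\sigma$ and $\sigma'$.

First we find an open subgroup $\Pi\subset\pi_1(A_2)$, normalized by $\sigma$, such that $\widetilde Z/(\Pi\rtimes\langle\sigma\rangle)$ has $p$-rank at least $2$.

Take the maximal abelian étale cover of $A_2$ of exponent $\ell$, for a large prime $\ell$. Since $A_2/\sigma$ is rational, $\sigma$ has no non-zero invariants in $H_1(A_2,\mathbf Z/\ell)$. So $\sigma$ has exactly one fixed point on this cover. By Riemann–Hurwitz, the quotient by $\sigma$ has genus at least $2$.

By Raynaud [Ra, Théorème 4.3.1], a curve of genus at least $2$ has cyclic étale covers of large prime degree with ordinary Prym variety. Such a cover has $p$-rank at least $2$. Pulling one back from the quotient gives $\Pi$.

Put $G=\Pi\rtimes\langle\sigma\rangle$, and let $\varepsilon:G\to\mathbf Z/p$ be the projection with $\varepsilon(\sigma)=1$. Define $\Pi',G',\varepsilon'$ in the same way from $A_n$ and $\sigma'$. The group $\Pi_0=\Pi\cap\Pi'$ is open in both $G$ and $G'$.

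Étale $\mathbf Z_p$-covers of $\widetilde Z/G$ and $\widetilde Z/G'$ give characters
$$\chi:G\to\mathbf Z_p,\qquad\chi':G'\to\mathbf Z_p$$
that kill every element with a fixed point. Restriction of such characters to $\Pi_0$ is injective. Since the $p$-ranks are at least $2$, we may choose $\chi$ and $\chi'$ with linearly independent restrictions. Then $(\chi,\chi')(\Pi_0)\supset p^r\mathbf Z_p^2$ for some $r$. Define an open subgroup
$$U=\{\gamma\in G:\ \chi(\gamma)\equiv p^r\varepsilon(\gamma)\bmod p^{r+1}\},$$
and define $U'\subset G'$ in the same way.

An element of $U$ with a fixed point has $\chi=0$, hence $\varepsilon=0$. So it lies in $\Pi$ and is trivial. Thus $U$ acts freely on $\widetilde Z$, and so does $U'$. We obtain a correspondence
$$\mathcal X=\bigl(\widetilde Z/U\leftarrow\widetilde Z/(U\cap U')\to\widetilde Z/U'\bigr).$$

Choose $\gamma\in\Pi_0$ with $\chi(\gamma)=p^r$ and $\chi'(\gamma)=0$. Then $\gamma\in U'$ and $\sigma\gamma\in U$. So $\sigma\in\langle U,U'\rangle$. By symmetry, $\sigma'\in\langle U,U'\rangle$.

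### Step 3: there is no clump

Suppose $\mathcal X$ has a clump. Lemma 2.1 gives a rational section $\omega\ne0$ of $\Omega^N$ with $p\nmid N$. Its pullback to $\widetilde Z$ is invariant under $U$ and $U'$, hence under $\sigma$ and $\sigma'$.

Apply (9.1) at $\tilde z$ to both automorphisms. It follows that $p$ divides $n-2=(p-3)/2$. This is false for $p\ge5$. So $\mathcal X$ has no clump.

### Step 4: properties (1) and (2)

Let $\mathcal X$ be any correspondence over $\mathbb F$ with no clump. By Theorem B, it has no non-trivial first order deformation. So its universal deformation ring is a quotient of $W(\mathbb F)$. By Theorem B again, this ring does not map onto $W_2(\mathbb F)$. This proves (1).

For (2), consider a set of places of $\mathbb F(Z)^{\rm sep}$ that is stable under both Galois groups and has finite image in $Z$. Such a set is empty, since otherwise its image would be a clump.

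Potentially good reduction is an isogeny invariant. So $A$ has potentially good reduction everywhere. If $A$ is a Drinfeld module, we get a map from a projective curve to an affine coarse moduli scheme. This map is constant, which proves (2) in that case.

If $A$ is an abelian variety, it extends to an abelian scheme over a smooth projective curve covering $Z$. The set of places where its Newton polygon jumps is also empty, by the same observation.

By Oort and Zink [OZ, Theorem 2.1], a $p$-divisible group with constant Newton polygon over a normal base is isogenous to a completely slope divisible one. So after an isogeny, $A[p^\infty]$ has a filtration in which each graded piece is isomorphic to one of its own Frobenius pullbacks. The Hodge bundle of each piece then has degree zero, and hence so does the Hodge bundle of $A$.

The Hodge line bundle is ample on the moduli space of polarized abelian varieties [FC, Chapter V]. So the moduli map is constant. This proves (2). ∎
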